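\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\proofend}{\hspace*{\fill}$\Box$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pp}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Planar overdetermined problems with unbounded boundary]{Rigidity and non-rigidity of planar overdetermined elliptic problems with unbounded boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider positive solutions of
\[
\left\{\begin{array}{ll}
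\Delta u+f(u)=0 & \mbox{in }\ \Omega\\
u=0 & \mbox{on }\ \pp\Omega\\
\la\nabla u,\nu\ra=\textnormal{constant} & \mbox{on }\ \pp\Omega
\end{array}\right.
\]
in a planar domain whose boundary is connected and unbounded. We prove that either $\Omega$ is a half-plane or its complement lies in a wedge of angle less than $\pi$. Here $f$ is any locally Lipschitz function, the constant may vanish, and nothing is assumed on the growth of $u$. If $f$ is Lipschitz and $u$ is unbounded, the complement is convex. We also show that the exterior of a parabola carries a bounded solution with $f(u)=u-1$ and zero Neumann data. Thus the conjecture of Berestycki, Caffarelli and Nirenberg for planar domains with unbounded boundary, which is known for nonzero Neumann data, is false in the remaining case.
\end{abstract}

\maketitle

\section{Introduction}

Consider a connected open set $\Omega\subset\R^n$, $n\ge2$, with nonempty boundary of class $C^2$ and exterior unit normal $\nu$. We ask what shape $\Omega$ must have if the problem
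\begin{equation}\label{pb}
\left\{\begin{array}{ll}
\Delta u+f(u)=0 & \mbox{in }\ \Omega\\
u>0 & \mbox{in }\ \Omega\\
u=0 & \mbox{on }\ \pp\Omega\\
\la\nabla u,\nu\ra=\alpha & \mbox{on }\ \pp\Omega
\end{array}\right.
\end{equation}
has a solution $u\in C^2(\ov\Omega)$. Throughout the paper $f:[0,\infty)\to\R$ is locally Lipschitz and $\alpha\le0$ is a constant. The notation $C^2(\ov\Omega)$ implies no global bound on $u$ or on its derivatives.

\medskip

By the theorem of J. Serrin \cite{Serrin}, see also \cite{PS}, the only bounded domains of this kind are balls. For general domains, H. Berestycki, L. Caffarelli and L. Nirenberg \cite{BCN} proposed the following statement.

\medskip

{\it Conjecture (BCN).} If $\R^n\setminus\ov\Omega$ is connected and \eqref{pb} has a bounded solution, then $\Omega$ is a ball, a half-space, a round cylinder $B^k\times\R^{n-k}$, or the complement of one of these.

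\medskip

Counterexamples were found by P. Sicbaldi \cite{Sic} among perturbed cylinders for $n\ge3$, by M. del Pino, F. Pacard and J. Wei \cite{DPW} among epigraphs for $n\ge9$, and by A. Ros, D. Ruiz and P. Sicbaldi \cite{RRS2} among complements of compact sets for $n\ge2$.

\medskip

For planar domains with unbounded boundary, the known results support the conjecture. A. Farina and E. Valdinoci \cite{FV} proved it for monotone solutions with bounded gradient. The main theorem of A. Ros and P. Sicbaldi in \cite{RS}, which is our starting point, proves it if $\Omega$ lies in a half-plane and $|\nabla u|$ is bounded, and also if $f(t)\ge\lambda t$ with $\lambda>0$. K. Wang and J. Wei \cite{WW} treated epigraphs with nonlinearities of Allen-Cahn type. The strongest result is due to A. Ros, D. Ruiz and P. Sicbaldi \cite{RRS1}: the conjecture holds for every $f$, provided that $\alpha\ne0$.

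Less is known about unbounded solutions. The harmonic case is covered by the classification of M. Traizet \cite{Tr}. N. Beuvin and A. Farina \cite{BF} ask when an epigraph carrying a possibly unbounded solution has to be a half-space, and they answer this for several classes of epigraphs bounded from below. Their rigidity criterion in the plane requires a monotone solution with $\int_{\Omega\cap B_R}|\nabla u|^2=o(R^2\log R)$.

\medskip

This leaves two questions in the plane: what happens when $\alpha=0$, and what happens when the growth of $u$ is not controlled. Our main result concerns both.

\begin{theorem}\label{Tmain}
Let $u$ solve \eqref{pb} in a domain $\Omega\subset\R^2$ whose boundary is connected and unbounded.
\begin{itemize}
\item[(A)] Either $\Omega$ is a half-plane and $u$ depends on one variable, or $\R^2\setminus\Omega$ is contained in a wedge of angle less than $\pi$. In particular, if $\Omega$ is contained in a half-plane, then it is a half-plane.
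\item[(B)] If $f$ is globally Lipschitz and $u$ is unbounded, then $\R^2\setminus\Omega$ is convex.
\end{itemize}
Moreover, the second alternative in {\rm (A)} occurs with $u$ bounded and $\alpha=0$, and it occurs with $u$ unbounded, $\alpha\ne0$ and angles arbitrarily close to $\pi$.
\end{theorem}

Part (A) has no hypothesis on $f$, $\alpha$ or $u$ beyond \eqref{pb}. Together with Serrin's theorem it gives both cases of the main theorem of \cite{RS}, since the condition $f(t)\ge\lambda t$ prevents $\Omega$ from containing large discs \cite[Proposition 3.1]{RS}. It also settles the question of \cite{BF} for all planar $C^2$ epigraphs bounded from below. The last sentence of the theorem shows that the angle in (A) is optimal, and that neither hypothesis of \cite{RRS1} can be removed. The bounded example is explicit: the domain is the exterior of a parabola.

\section{Rigidity without growth conditions. Statement of the results}

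As in \cite{RS}, a domain where \eqref{pb} can be solved is called {\it $f$-extremal}. We write $K=\R^n\setminus\Omega$, we extend $u$ by zero on $K$, and we denote by $N=-\nu$ the inward normal, so that $\nabla u=|\alpha|N$ on $\pp\Omega$. We set
\[
W(t)=\frac{\alpha^2}{2}-\int_0^tf(s)\,ds,\qquad P=\frac12|\nabla u|^2-W(u).
\]
Then $\Delta u=W'(u)$, and $P\in C^1(\ov\Omega)$ vanishes on $\pp\Omega$. If $f(0)\ge0$, then $\Delta u\le Cu$ near any boundary point, and Hopf's lemma gives $\alpha<0$. Hence
\begin{equation}\label{f0}
\alpha=0\quad\Longrightarrow\quad f(0)<0 .
\end{equation}

The guiding idea of \cite{RS} is that $f$-extremal domains behave like surfaces of constant mean curvature. Two classical theorems on minimal surfaces in $\R^3$, the Bernstein theorem and the half-space theorem of D. Hoffman and W. H. Meeks \cite{HoM}, need no growth assumption. Our first two results are of the same nature.

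\begin{theorem}\label{T1}
Let $\Omega\subset\R^2$ be an $f$-extremal domain bounded by one proper arc. If $K$ is not contained in a wedge of angle less than $\pi$, then $\Omega$ is a half-plane and $u$ depends only on the distance to $\pp\Omega$.
\end{theorem}

The arguments of \cite{FV,RS,RRS1,BF} pass from monotonicity to rigidity by an integral inequality with logarithmic cut-off functions, and this is where a growth condition enters. We replace that step by a maximum principle on bounded regions. It applies to the function $(a-y)P-B$, where $B$ is a component of the flux of the stress tensor, and it yields the inequality $P\le0$ when $a\to\infty$.

For bounded entire solutions this inequality is due to L. Modica \cite{Mod}. For bounded solutions of \eqref{pb} it was studied by D. Ruiz, P. Sicbaldi and J. Wu \cite{RSW}, who deduce from a sign condition on $W$ that $K$ is mean convex. For unbounded solutions we show that no sign condition has to be assumed.

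\begin{theorem}\label{T2}
Assume that $|f(t)|\le\Lambda(1+t)$ for some $\Lambda>0$. Let $u$ be an unbounded solution of \eqref{pb} in a domain $\Omega\subset\R^n$ of arbitrary topology. Then:
\begin{enumerate}
\item[(R1)] $P\le0$ in $\Omega$, and $K$ is mean convex, that is, $\dv N\ge0$ on $\pp\Omega$. If $n=2$, every component of $K$ is convex.
\item[(R2)] If $\pp\Omega$ contains an open piece of a hyperplane, then $\Omega$ is a half-space.
\item[(R3)] If $n\le3$ and $\Omega$ is contained in a half-space, then $\Omega$ is a half-space.
\end{enumerate}
\end{theorem}

For bounded solutions we can rely on the following known result.

\begin{theorem}\label{TRRS}
{\rm (A. Ros, D. Ruiz and P. Sicbaldi, \cite{RRS1}).} If $\Omega\subset\R^2$ has connected unbounded boundary and \eqref{pb} has a bounded solution with $\alpha\ne0$, then $\Omega$ is a half-plane.
\end{theorem}

The next two theorems show that this statement fails when $\alpha=0$, and also when $u$ is unbounded.

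\begin{theorem}\label{T3}
Let $K\subset\R^2$ be the closed convex region bounded by any parabola or any ellipse, and let $\Omega=\R^2\setminus K$. There exists $u\in C^\infty(\ov\Omega)$ such that
\[
\Delta u+u-1=0\ \mbox{ and }\ 0<u<2\ \mbox{ in }\Omega,\qquad u=|\nabla u|=0\ \mbox{ on }\pp\Omega .
\]
\end{theorem}

Taking products with $\R^{n-2}$, we obtain epigraphs that contradict Conjecture (BCN), with $\alpha=0$, in every dimension $n\ge2$. The same conics appear in M. Sakai's classification of null quadrature domains \cite{Sak}, which corresponds to $f\equiv-1$ and to solutions of quadratic growth. Analytic continuation for Cauchy problems with data on a quadric was studied by G. Johnsson \cite{Joh}. The point of Theorem \ref{T3} is the two-sided bound on $u$.

\begin{theorem}\label{T4}
Let $f(t)=-t$ and $\alpha=-1$. For every small $\ep>0$ there is a uniformly Lipschitz function $\varphi$, with $\varphi(x)+|x|\tan\ep$ bounded, such that \eqref{pb} has an unbounded solution in $\{y>\varphi(x)\}$.
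\end{theorem}

Theorem \ref{Tmain} follows from Theorems \ref{T1}, \ref{T2}, \ref{T3} and \ref{T4}. Adding Theorem \ref{TRRS} and \eqref{f0}, we get the following picture.

\begin{corollary}\label{cor1}
Let $f$ be globally Lipschitz and let $\Omega\subset\R^2$ be an $f$-extremal domain bounded by one proper arc. If $\Omega$ is not a half-plane, then $K$ lies in a wedge of angle less than $\pi$, and either
\begin{enumerate}
\item[i.] $u$ is unbounded and $K$ is strictly convex, or
\item[ii.] $u$ is bounded, $\alpha=0$ and $f(0)<0$.
\end{enumerate}
Both cases occur.
\end{corollary}

Statement (T8) of \cite{RS} says that, for Lipschitz $f$, an $f$-extremal domain contained in a half-plane is a disc, an epigraph, or a symmetric band $\{|y|<\varphi(x)\}$ with $\varphi$ bounded. Theorem \ref{T1} and Statement (R3) sharpen it.

\begin{corollary}
Let $f$ be globally Lipschitz. An $f$-extremal domain contained in a half-plane is a disc, a half-plane or a symmetric band. Unless it is a half-plane, the solution is bounded.
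\end{corollary}

\noindent{\bf Open problems.} We do not classify the domains in Corollary \ref{cor1}. In particular, we do not know whether $K$ must be convex in case ii, nor for which functions $f$ that case occurs. We also do not know whether the linear growth of $f$ is needed in Theorem \ref{T2}.

\medskip

\noindent{\bf Plan of the paper.} Theorem \ref{T1} is proved in Sections \ref{s:mov} and \ref{s:flux}, and Theorem \ref{T2} in Section \ref{s:unb}. Sections \ref{s:con} and \ref{s:wed} contain the two constructions and can be read independently of the rest.

\section{Monotonicity of the solution via the moving plane method}\label{s:mov}

In this section $\Omega\subset\R^2$ is an $f$-extremal domain bounded by one proper arc $\Gamma$. Thus $\Omega$ is unbounded and simply connected, and $K$ is unbounded and connected. We use the tilted planes of N. J. Korevaar, R. Kusner and B. Solomon \cite{KKS}, which were brought to \eqref{pb} in \cite{RS,RRS1}; related arguments for the Dirichlet problem in a half-plane are in \cite{BCN2,DS}. We give full proofs, because $\alpha$ may vanish and because the next section needs a precise description of the regions involved.

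\medskip

Differentiating $|\nabla u|^2=\alpha^2$ along $\Gamma$ if $\alpha\ne0$, and $\nabla u=0$ if $\alpha=0$, we find that on $\Gamma$
\begin{equation}\label{hess}
N\mbox{ is an eigenvector of }D^2u,\qquad\mbox{and }\ D^2u=-f(0)\,N\otimes N\ \mbox{ if }\alpha=0 .
\end{equation}
Given a unit vector $e$, we say that {\it $u$ increases at $z\in\ov\Omega$ in the direction $e$} if either $z\in\Omega$ and $\pp_eu(z)>0$, or $z\in\Gamma$ and $\la N(z),e\ra>0$.

\begin{lemma}\label{local}
Suppose that $u$ increases at $z$ in the direction $e$. If $(\zeta,e',s)\in\ov\Omega\times S^1\times(0,\infty)$ is close enough to $(z,e,0)$, then $u$ increases at $\zeta$ in the direction $e'$, and $u(\zeta+se')>u(\zeta)$.
\end{lemma}

\textit{Proof.} This is clear if $z\in\Omega$. If $z\in\Gamma$, then near $z$ the domain is an epigraph in the direction $e'$, and it suffices to see that $\pp_{e'}u>0$ in $\Omega$ near $z$. For $\alpha\ne0$ this holds by continuity. For $\alpha=0$, the function $\pp_{e'}u$ vanishes on $\Gamma$, and $\pp^2_{e'}u>0$ near $z$ by \eqref{f0} and \eqref{hess}. \proofend

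\begin{definition}
Let $X\subset\ov\Omega$ be compact, $e\in S^1$ and $a\in\R$. We say that $M(X,e,a)$ holds if, at every $z\in X$ with $\la z,e\ra\le a$, the function $u$ increases in the direction $e$ and
\[
u(z+se)>u(z)\qquad\mbox{for }\ 0<s\le2\,(a-\la z,e\ra).
\]
\end{definition}

This property passes to smaller values of $a$. It is also {\it open in $(e,a)$}. Indeed, suppose that it holds for $(e,a)$ and fails for $(e_j,a_j)\to(e,a)$ at points $z_j\to z$. By Lemma \ref{local}, for large $j$ the failure means that $u(z_j+s_je_j)\le u(z_j)$ for some admissible $s_j$, and we may assume $s_j\to s$. The case $s>0$ contradicts $M(X,e,a)$, and the case $s=0$ contradicts Lemma \ref{local}.

\medskip

The next lemma is Serrin's reflection argument for a cap that is partly bounded by a wall $J$.

\begin{lemma}\label{wall}
Let $J\subset\ov\Omega$ be a compact set, possibly empty, such that $M(J,e,a)$ holds. If $T$ is a bounded component of $\{z\in\Omega\setminus J:\la z,e\ra<a\}$, then $M(\ov T,e,a)$ holds.
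\end{lemma}

\textit{Proof.} The condition $M(\ov T,e,b)$ is void for very negative $b$, and it is open in $b$. So we fix $b\le a$, assume it for all smaller values, and prove it for $b$. Let $H=\{\la z,e\ra<b\}$, let $z^*$ be the mirror image of $z$ in $\pp H$, and put $w(z)=u(z^*)-u(z)$. By continuity $w\ge0$ on $\ov T\cap H$. We have to show that
\begin{enumerate}
\item $w>0$ on $\ov T\cap H$;
\item $u$ increases in the direction $e$ at each point of $\ov T\cap\pp H$.
\end{enumerate}
Both assertions hold at points of $J$, and (2) holds at points of $\Gamma$ where $N=e$. Every other point to be examined has a neighbourhood $U$, disjoint from $J$, such that $U\cap\Omega\cap\{\la z,e\ra<a\}$ is connected and hence contained in $T$. Near such a point, $T\cap H$ coincides with $\Omega\cap H$.

Since $w\ge0$, the mirror image of $T\cap H$ lies in $\Omega$. So $\Delta w+cw=0$ in $T\cap H$ with $c$ bounded. Suppose that $w\equiv0$ on a component $V$ of $T\cap H$. Then $\ov V\cap H$ does not meet $J$, so $V$ is a component of $\Omega\cap H$. As $u(z^*)=u(z)$ on $\ov V$, the bounded set $\Omega\cap(\ov V\cup\ov V^*)$ is open and closed in $\Omega$. This is impossible because $\Omega$ is connected and unbounded. By the strong maximum principle, $w>0$ in $T\cap H$.

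If (1) fails at $z$, then $z$ and $z^*$ both belong to $\Gamma$. Near $z^*$ the mirror image of $\Omega$ lies in $\Omega$, so $N(z^*)$ is the mirror image of $N(z)$. Hence $\nabla w(z)=0$, against Hopf's lemma. This proves (1).

Let $z\in\ov T\cap\pp H$, $z\notin J$. If $z\in\Omega$, Hopf's lemma gives $-2\pp_eu(z)=\pp_ew(z)<0$. Suppose that $z\in\Gamma$. If $\la N(z),e\ra<0$, then Lemma \ref{local} gives $\pp_eu<0$ at the points $z+tN(z)\in T\cap H$ with $t>0$ small, against our assumption on the values below $b$. If $\la N(z),e\ra=0$, then $T\cap H$ has a right-angled corner at $z$, and by \eqref{hess} the function $w$ vanishes there together with its first and second derivatives. Serrin's corner lemma (\cite{Serrin}, and \cite[Lemma S]{GNN} for equations with a zero order term) says that a positive solution cannot do so. This proves (2). \proofend

We shall use the following remark to find bounded components. Let $\sigma$ be a simple polygonal arc with its two endpoints on $\Gamma$ and all its other points in $\Omega$. Together with a subarc of $\Gamma$ it forms a Jordan curve, which encloses a bounded region $D(\sigma)$. A connected subset of $\Omega\setminus\sigma$ that meets $D(\sigma)$ is contained in $D(\sigma)$.

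\begin{lemma}\label{position}
Suppose that $K$ is not contained in a wedge of angle less than $\pi$. Then, after a rigid motion, the following holds with $O=(0,0)$ and $e_0=(0,1)$:
\begin{enumerate}
\item $O\in\Gamma$, $\la N(O),e_0\ra>0$ and $\{x=0,\ y>0\}\subset\Omega$;
\item for all $a,\delta>0$, both half-lines $\{y=a-\delta|x|,\ \pm x>0\}$ meet $K$.
\end{enumerate}
\end{lemma}

\textit{Proof.} Fix $p\in\Gamma$. We first recall why the half-line $\{p+tN(p):t>0\}$ lies in $\Omega$ \cite[Lemma 7.1]{RS}. Otherwise its initial segment is an arc $\sigma$ as above. Let $e\perp N(p)$ point out of $D(\sigma)$ along $\sigma$. The component of $\{z\in\Omega:\la z-p,e\ra<0\}$ adjacent to $\sigma$ is bounded, and Lemma \ref{wall} with $J=\emptyset$ gives $\la N(p),e\ra>0$, which is false.

Let $\omega\in(0,2\pi)$ be the polar angle around $p$ measured from this half-line. Let $\omega_-$ and $\omega_+$ be the lower and upper limits of $\omega(z)$ as $z\to\infty$ in $K$. If $\omega_+-\omega_-<\pi$, then $K$ lies in the union of a disc and a wedge of angle less than $\pi$, and so in a translate of that wedge. Hence $\beta=\pi-(\omega_+-\omega_-)/2$ belongs to $[0,\pi/2]$.

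If $\beta=0$, we take $O=p$ and $e_0=N(p)$. Then (1) holds, and $K$ contains points with arbitrarily large $y$ on each side of the $y$-axis.

If $\beta>0$, we rotate so that $-e_0$ has polar angle $(\omega_++\omega_-)/2$. Then $(\pm\sin\beta,\cos\beta)$ are limits of $z/|z|$ along divergent sequences in $K$, while $e_0$ is not. Since $K$ is connected, it meets every vertical line, in a set that is bounded above. By Sard's theorem we can choose a vertical line transversal to $\Gamma$. We take as $O$ the highest point of $K$ on it, and (1) holds.

In both cases $K$ meets each of the regions $\{y>a-\delta|x|,\ \pm x>0\}$. It is connected, contains $O$ and avoids the positive $y$-axis, so (2) follows. \proofend

In these coordinates, for $a>0$ and $0<\ep<\pi/2$ we put
\[
J_a=\{0\}\times[0,a],\qquad e^\pm_\ep=(\pm\sin\ep,\cos\ep).
\]
We let $C_a$ be the component of $\Omega\cap\{y<a\}$ that contains $\{0\}\times(0,a)$. These sets increase with $a$. By path connectedness $C_b=\bigcup_{a<b}C_a$ and $\Omega=\bigcup_{a>0}C_a$. Finally, we let $T^\pm_{a,\ep}$ be the component of
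\[
\{z\in\Omega\setminus J_a:\ \la z,e_\ep^\pm\ra<a\cos\ep\}
\]
that is adjacent to $J_a$ on the side $\pm x>0$.

\begin{proposition}\label{mono}
In the situation of Lemma \ref{position}, the following holds for every $a>0$.
\begin{enumerate}
\item The sets $T^\pm_{a,\ep}$ are bounded, and each point of $C_a\setminus J_a$ belongs to one of them for all small $\ep$.
\item $M(J_a,e_0,a)$ holds, and $M(\ov{T^\pm_{a,\ep}},e^\pm_\ep,a\cos\ep)$ holds for all small $\ep$.
\end{enumerate}
In particular, $u$ has no critical points in $\Omega$.
\end{proposition}

\textit{Proof.} Let $\sigma$ consist of $J_a$ and of the segment that goes from $(0,a)$ along $\{y=a-x\tan\ep,\ x>0\}$ up to the first point of $K$. Near $(0,a)$ this arc separates two sectors. One of them meets the half-line $\{x=0,\ y>a\}$, which lies outside $D(\sigma)$. So the other one lies in $D(\sigma)$, and therefore $T^+_{a,\ep}\subset D(\sigma)$. The same argument applies on the left.

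Given $z\in C_a\setminus J_a$, join it to $J_a$ by a path in $C_a$, stopped when it first reaches $J_a$. For small $\ep$ this compact path lies below both tilted lines. So $z$ belongs to $T^+_{a,\ep}$ or to $T^-_{a,\ep}$, according to the side from which the path arrives. This proves (1).

Suppose that $M(J_a,e_0,a)$ holds. By openness $M(J_a,e^\pm_\ep,a\cos\ep)$ holds for small $\ep$, and Lemma \ref{wall} gives the second assertion in (2). Letting $\ep\to0$ and using (1), we obtain
\begin{equation}\label{refl}
u(x,2a-y)\ge u(x,y)\qquad\mbox{in }C_a .
\end{equation}

It remains to prove $M(J_a,e_0,a)$ for all $a$. This condition is the same as $M(J_{a'},e_0,a)$ for any $a'\ge a$, so it is open in $a$. By Lemma \ref{local} it holds for small $a$. Assume that it holds for all $a<b$. By \eqref{refl}, the function $w(x,y)=u(x,2b-y)-u(x,y)$ is nonnegative in $C_b$. It solves there an equation $\Delta w+cw=0$ with $c$ locally bounded, and $w(O)=u(0,2b)>0$. Hence $w>0$ in $C_b$, and Hopf's lemma gives $u_y(0,b)>0$. Thus $M(J_b,e_0,b)$ holds, and (2) is proved.

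Every point of $\Omega$ lies in some $J_a$, or in some $T^\pm_{a,\ep}$ with $\ep$ as small as we wish. By (2) it is not a critical point. \proofend

\section{A gradient estimate via the flux}\label{s:flux}

We keep the assumption that $\Omega\subset\R^2$ is bounded by one proper arc $\Gamma$. From $\Delta u=W'(u)$ we get
\begin{equation}\label{dP}
P_x=u_yu_{xy}-u_xu_{yy},\qquad P_y=u_xu_{xy}-u_yu_{xx}.
\end{equation}
It follows that for each $e\in\R^2$ the vector field $(\pp_eu)\nabla u-Pe$ has zero curl. For instance, when $e=(0,1)$ this is the identity $(u_xu_y)_y=(u_y^2-P)_x$. On $\Gamma$ this field has no tangential component. Since $\Omega$ is simply connected and $\Gamma$ is connected, there is a unique $B_e\in C^1(\ov\Omega)$ with
\[
\nabla B_e=(\pp_eu)\nabla u-Pe\quad\mbox{in }\Omega,\qquad B_e=0\quad\mbox{on }\Gamma,
\]
and it depends linearly on $e$. The functions $B_e$ are the components of the flux of the stress tensor across an arc that starts on $\Gamma$. The flux across a band is used by L. Hauswirth and P. Mira in \cite{HM}. Up to a constant factor, the $B_e$ are also the first derivatives of the stress function that P. Smyrnelis \cite{Smy} relates to Modica's estimate.

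For a unit vector $e$ and $a\in\R$ we define
\[
Z_{e,a}=\rho\,P-B_e,\qquad\mbox{where }\ \rho(z)=a-\la z,e\ra .
\]
This function vanishes on $\Gamma$, and
\begin{equation}\label{dZ}
\nabla Z_{e,a}=\rho\,\nabla P-(\pp_eu)\nabla u .
\end{equation}
The key fact is that it solves an elliptic equation with no zero order term.

\begin{lemma}\label{eqZ}
In the open set $\{z\in\Omega:\rho>0,\ \nabla u\ne0\}$, the function $Z=Z_{e,a}$ is a weak solution of
\[
\dv\left(\frac{\nabla Z}{|\nabla u|^2}\right)+\frac{2\la\tau,e\ra}{\rho\,|\nabla u|^2}\,\la\tau,\nabla Z\ra=0,
\]
where $\tau$ is a unit vector orthogonal to $\nabla u$. In particular, $Z$ obeys the strong maximum principle there.
\end{lemma}

\textit{Proof.} Write locally $\xi=\nabla u/|\nabla u|=(\cos\theta,\sin\theta)$ and $\tau=(-\sin\theta,\cos\theta)$, with $\theta$ of class $C^1$. Since $|\nabla u|^2\nabla\theta=u_x\nabla u_y-u_y\nabla u_x$, formulas \eqref{dP} read
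\[
\frac{\nabla P}{|\nabla u|^2}=(-\theta_y,\theta_x)=(\pp_\xi\theta)\,\tau-(\pp_\tau\theta)\,\xi .
\]
This field has zero divergence in the sense of distributions. Therefore
\[
\dv\left(\frac{\rho\,\nabla P}{|\nabla u|^2}\right)=-\la\tau,e\ra\,\pp_\xi\theta+\la\xi,e\ra\,\pp_\tau\theta .
\]
On the other hand, $\nabla\la\xi,e\ra=\la\tau,e\ra\nabla\theta$ and $\dv\xi=\pp_\tau\theta$, so
\[
\dv\big(\la\xi,e\ra\,\xi\big)=\la\tau,e\ra\,\pp_\xi\theta+\la\xi,e\ra\,\pp_\tau\theta .
\]
Subtracting and using \eqref{dZ}, we get $\dv(|\nabla u|^{-2}\nabla Z)=-2\la\tau,e\ra\,\pp_\xi\theta$. Again by \eqref{dZ}, we have $\la\tau,\nabla Z\ra=\rho\,|\nabla u|^2\,\pp_\xi\theta$, and the equation follows. Its coefficients are continuous, so \cite[Theorem 8.19]{GT} applies. \proofend

\begin{proposition}\label{modica2}
If $K$ is not contained in a wedge of angle less than $\pi$, then $P\le0$ in $\Omega$.
\end{proposition}

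\textit{Proof.} We use the notation of Proposition \ref{mono}, and we recall that $u$ has no critical points. Fix $a>0$ and a sign. For small $\ep$, write $T=T^\pm_{a,\ep}$, $e=e^\pm_\ep$ and $Z_\ep=Z_{e,a\cos\ep}$. By Lemma \ref{eqZ}, the maximum of $Z_\ep$ over the compact set $\ov T$ is attained on $\pp T$.

A point of $\pp T\setminus(\Gamma\cup J_a)$ lies on the line $\la z,e\ra=a\cos\ep$, and $T$ contains a half-disc centred at it. At such a point \eqref{dZ} and Proposition \ref{mono} give
\[
\pp_eZ_\ep=-(\pp_eu)^2<0,
\]
so it is not a maximum point. Since $Z_\ep=0$ on $\Gamma$ and $O\in\Gamma\cap J_a$, we conclude that $Z_\ep\le\max_{J_a}Z_\ep$ in $T$.

Now let $\ep\to0$. The functions $Z_\ep$ converge to $Z=Z_{e_0,a}$ locally uniformly in $\ov\Omega$. Using both signs, we obtain
\[
Z\le m:=\max_{J_a}Z\qquad\mbox{in }C_a .
\]
Suppose that $m>0$. This maximum is not attained at $O$. It is not attained at $(0,a)$ either, because $Z_y=-u_y^2<0$ there. So it is attained at a point of $C_a$, and Lemma \ref{eqZ} gives $Z\equiv m$ in $C_a$. This contradicts $Z(O)=0$. Hence $Z\le0$, that is,
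\[
P\le\frac{B_{e_0}}{a-y}\qquad\mbox{in }C_a .
\]
The function $B_{e_0}$ does not depend on $a$, and each point of $\Omega$ lies in $C_a$ for all large $a$. We conclude by letting $a\to\infty$. \proofend

We now turn this estimate into a curvature bound, in any dimension. For $\alpha\ne0$ one can differentiate $P$ at the boundary, as in \cite[Section 8]{RS} and \cite{RSW}. The following comparison also covers $\alpha=0$.

By \eqref{f0}, either $W(0)>0$ or $W'(0)>0$. So on any interval $(0,t_0)$ where $W>0$, the formula
\begin{equation}\label{phi}
\phi^{-1}(t)=\int_0^t\frac{ds}{\sqrt{2W(s)}}
\end{equation}
defines an increasing function $\phi$ with $\phi''+f(\phi)=0$, $\phi(0)=0$ and $\phi'(0)=|\alpha|$. We denote by $d$ the distance to $K$.

\begin{lemma}\label{convex}
Let $\Omega\subset\R^n$ be any $f$-extremal domain. If $P\le0$ in $\Omega$, then $\dv N\ge0$ on $\pp\Omega$. If moreover $n=2$, then every component of $K$ is convex.
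\end{lemma}

\textit{Proof.} The hypothesis says that $|\nabla\phi^{-1}(u)|\le1$ where $0<u<t_0$. Integrating along the segment to a nearest boundary point, we get $u\le\phi(d)$ near any $z\in\pp\Omega$. Near $z$ the function $d$ is of class $C^2$ in $\ov\Omega$, and $\Delta d(z)=\dv N(z)$. If this number is negative, then
\[
\Delta\phi(d)+f(\phi(d))=\phi'(d)\,\Delta d<0
\]
in $\Omega$ near $z$. So $w=\phi(d)-u\ge0$ satisfies $\Delta w+cw<0$ with $c$ bounded, while $w(z)=0$ and $\nabla w(z)=0$. This contradicts Hopf's lemma. If $n=2$, the components of $K$ are thus closed, connected and locally convex, and hence convex. \proofend

\textit{Proof of Theorem \ref{T1}.} By Proposition \ref{modica2} and Lemma \ref{convex}, $K$ is convex. A closed convex planar set that contains no line lies in a wedge of angle less than $\pi$. So $K$ contains a line, and since $\pp K$ is connected, $K$ is a half-plane. Say $\Omega=\{y>0\}$. For each $s$, the function $u(x+s,y)-u(x,y)$ solves a linear equation with locally bounded potential and has zero Cauchy data on $\{y=0\}$. By unique continuation it vanishes identically. \proofend

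\section{Convexity properties for unbounded solutions}\label{s:unb}

In this section $\Omega\subset\R^n$ has arbitrary topology and $|f(t)|\le\Lambda(1+t)$. We begin with a rough estimate. For bounded solutions it is proved in a similar way in \cite{RSW}.

\begin{lemma}\label{rough}
There is a constant $C_0$ such that $|\nabla u|\le C_0(1+u)$ in $\Omega$.
\end{lemma}

\textit{Proof.} Let $z\in\Omega$, $r=\min\{1,d(z)\}$ and $m=\inf_{B_{r/2}(z)}u$. We have $\Delta u+cu=-c$ with $c=f(u)/(1+u)$ and $|c|\le\Lambda$. The Harnack inequality \cite[Theorems 8.17 and 8.18]{GT} gives $u\le C(m+r^2)$ in $B_{r/2}(z)$. The interior gradient estimate then gives
\[
|\nabla u(z)|\le C\,(m/r+r),
\]
with $C$ depending only on $n$ and $\Lambda$. This suffices if $r=1$.

If $r<1$, the ball $B_r(z)$ touches $\pp\Omega$ at some point $\zeta$. Let $\varrho$ be the distance to $z$, and put
\[
\tilde u=u+\frac{\Lambda}{2n}(r^2-\varrho^2),\qquad \psi=e^{-k\varrho^2/r^2}-e^{-k},
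\]
where $k>0$ satisfies $k^2-2nk\ge\Lambda$. In the annulus $r/2<\varrho<r$ we have $\Delta\tilde u\le\Lambda\tilde u$ and $\Delta\psi\ge\Lambda\psi$, so $\tilde u\ge m\psi$ there. Comparing normal derivatives at $\zeta$, we get $2ke^{-k}m/r\le|\alpha|+\Lambda$. \proofend

The next lemma produces the sign of $W$. It slides a radial function under the graph of $u$, a device also used in \cite{RS,RRS1}.

\begin{lemma}\label{sign}
If $u$ is unbounded, then $W\ge0$ on $[0,\infty)$.
\end{lemma}

\textit{Proof.} Otherwise $W$ attains a negative regular value. Let $t_1$ be the first point where it does. Then $W(t_1)<0$, $W>W(t_1)$ on $[0,t_1)$, and $f(t_1)>0$. Consider
\[
\psi''+\delta\psi'+f(\psi)=0,\qquad\psi(0)=t_1,\quad\psi'(0)=0 .
\]
For $\delta=0$ we have $\psi'^2=2W(\psi)-2W(t_1)$. So $\psi$ reaches zero at a finite time $\ell$, with $\psi'<0$ on $(0,\ell]$ and $|\psi'(\ell)|>|\alpha|$. By continuous dependence the same is true for a small $\delta>0$, which we fix. Let $R=(n-1)/\delta$, and define $v=t_1$ for $|z|\le R$ and $v=\psi(|z|-R)$ for $R\le|z|\le R+\ell$. Then $v$ is of class $C^{1,1}$ and $\Delta v+f(v)\ge0$.

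Consider the set of points $p\in\R^n$ such that $u>v(\cdot-p)$ on $\ov{B_{R+\ell}(p)}$. It is open and disjoint from $K$. It is not empty, because $\log(1+u)$ is unbounded and, by Lemma \ref{rough}, Lipschitz on $\R^n$. Let $p$ be a point of its boundary. Then $u\ge v(\cdot-p)$ on the closed ball, with equality somewhere, and the open ball lies in $\Omega$. By the strong maximum principle, equality holds at some point of $\pp B_{R+\ell}(p)$. That point belongs to $\pp\Omega$, and comparing normal derivatives gives $|\alpha|\ge|\psi'(\ell)|$, a contradiction. \proofend

Since $P$ need not be bounded, we cannot argue with its supremum as in \cite{Mod,RSW}. We compare it instead with functions of $u$ that blow up at a finite height.

\begin{proposition}\label{modican}
If $W\ge0$ on $[0,\infty)$, then $P\le0$ in $\Omega$.
\end{proposition}

\textit{Proof.} For $\ep>0$ let
\[
k(t)=\left(\frac1\ep-\frac{\log(1+t)}{2(n-1)C_0}\right)^{-1},\qquad0\le t<t_\ep,
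\]
where $t_\ep$ is the zero of the expression in parentheses. Then
\begin{equation}\label{k}
C_0(1+t)\,k'=\frac{k^2}{2(n-1)},\qquad\int_0^{t_\ep}k\,dt=\infty .
\end{equation}
For $A>0$, let $h_A\in C^2([0,t_\ep))$ solve $h'=k\sqrt{2(h+W)}$ with $h(0)=A$. When $A,\ep\to0$, we have $t_\ep\to\infty$ and $h_A\to0$ locally uniformly. So it is enough to prove that $P\le h_A(u)$ on $\{u<t_\ep\}$ for all $A$ and $\ep$.

Fix $\ep$. By Lemma \ref{rough}, $P$ is bounded above on $\{u<t_\ep\}$. Moreover $h_A\ge A$ and $\sqrt{2h_A(t)}\ge\int_0^tk$. Hence there is $t'<t_\ep$ such that $P-h_A(u)\le-1$ wherever $t'\le u<t_\ep$, for every $A$. The function
\[
S(A)=\sup\{P(z)-h_A(u(z)):\ z\in\ov\Omega,\ u(z)\le t'\}
\]
is continuous, and negative for large $A$. It remains to show that it never vanishes.

Suppose that $S(A)=0$, and write $h=h_A$. For $\eta>0$, let $z_\eta$ be a maximum point of
\[
\Phi_\eta=P-h(u)-\eta\sqrt{1+|z|^2}
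\]
on $\{z\in\ov\Omega:u\le t'\}$. As $\eta\to0$, both $\Phi_\eta(z_\eta)$ and $(P-h(u))(z_\eta)$ tend to $0$. Since $P-h(u)=-A$ on $\pp\Omega$, for small $\eta$ we have $0<u(z_\eta)<t'$, and so $\nabla\Phi_\eta(z_\eta)=0$. Along a sequence $\eta\to0$ we obtain, at the points $z_\eta$,
\[
u\to t\in[0,t'],\qquad|\nabla u|\to m:=\sqrt{2(h(t)+W(t))}>0,\qquad\mu:=\frac{\la\nabla P,\nabla u\ra}{|\nabla u|^2}\to h'(t).
\]
By Lemma \ref{rough}, $m\le C_0(1+t)$.

We have $\nabla P=D^2u\,\nabla u-\Delta u\,\nabla u$, and hence $\Delta P=|D^2u|^2-(\Delta u)^2$ in the sense of distributions. Thus $\Delta\Phi_\eta$ is a continuous function, and it is nonpositive at the maximum point $z_\eta$. The second derivative of $u$ in the direction of $\nabla u$ is $W'(u)+\mu$, and the trace of $D^2u$ on the orthogonal hyperplane is $-\mu$. Therefore $|D^2u|^2\ge(W'(u)+\mu)^2+\mu^2/(n-1)$. In the limit we get, at the value $t$,
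\[
0\ge(W'+h')^2+\frac{h'^2}{n-1}-W'^2-h''m^2-h'W' .
\]
The equation for $h$ gives $h'=km$ and $h''m^2=k'm^3+h'(h'+W')$. So the right hand side equals $m^2\big(k^2/(n-1)-k'm\big)$, which is positive by \eqref{k}. This is a contradiction. \proofend

\textit{Proof of Theorem \ref{T2}.} Statement (R1) follows from Lemma \ref{sign}, Proposition \ref{modican} and Lemma \ref{convex}.

Next we claim that $W>0$ on $(0,\infty)$. If $W(t_1)=0$ with $t_1>0$, then $W(t)\le C(t-t_1)^2$ near $t_1$, and $P\le0$ gives $|\nabla u|\le C|u-t_1|$ near the nonempty set $\{u=t_1\}$. By Gronwall's lemma this set is open and closed in $\Omega$, which is absurd. Since also $W\le C(1+t)^2$, the function $\phi$ of \eqref{phi} is defined and positive on $(0,\infty)$, and
\begin{equation}\label{upper}
u\le\phi(d)\qquad\mbox{in }\Omega .
\end{equation}

Suppose that $\Omega$ coincides with $\{x_n>0\}$ near a boundary point. By unique continuation, $u=\phi(x_n)$ on the adjacent component of $\Omega\cap\{x_n>0\}$. As $\phi>0$, this component is the whole half-space. Since $u$ vanishes on its boundary, it equals $\Omega$. This proves (R2).

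For (R3) we may assume that $n=3$, taking a product with $\R$ if necessary, and that $\inf_\Omega x_3=0$. By \eqref{upper}, $\phi(x_3)-u\ge0$ in $\Omega$. If $\ov\Omega$ meets $\{x_3=0\}$, this function and its gradient vanish at the contact point. Then it vanishes identically by Hopf's lemma and the strong maximum principle, and $\Omega=\{x_3>0\}$.

The other case is excluded by a barrier, as in \cite{HoM}. Suppose that $\ov\Omega\subset\{x_3>0\}$, and let $r=(x_1^2+x_2^2)^{1/2}$. There is $\delta>0$ such that $x_3\ge\delta$ on $\ov\Omega\cap\{r\le3\}$. The function $\Psi=x_3+\ep\log\log r$ attains its minimum over $\ov\Omega\cap\{r\ge3\}$, and for small $\ep\in(0,1)$ this minimum is less than $\delta$. So it is attained at a point with $r>3$, which lies on $\pp\Omega$ because $\nabla\Psi\ne0$. Comparing $\pp\Omega$ with the level surface of $\Psi$ at that point, we get
\[
\dv N\le\dv\frac{\nabla\Psi}{|\nabla\Psi|}=\frac1r\,\frac{d}{dr}\,\frac{\ep}{\sqrt{\log^2r+\ep^2r^{-2}}}<0,
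\]
against (R1). \proofend

\section{Bounded solutions outside a conic}\label{s:con}

We prove Theorem \ref{T3} by the classical method of plane waves \cite{John}. We write the characteristic function $\chi_\Omega$ as a superposition of functions of one variable, and we solve $\Delta u+u=\chi_\Omega$ one direction at a time. The bounds on $u$ will come from the sign of an elliptic integral, which we establish first.

\begin{lemma}\label{elliptic}
Let $p(\theta)$ be a real trigonometric polynomial of degree two with four simple zeros on the circle, and let $I$ be one of the two arcs where $p>0$. Let $\gamma$ be a small clockwise loop around $\ov I$ in the complex plane, and take the branch of $p^{1/2}$ that is positive on the upper side of $I$. Then
\[
\oint_\gamma p^{-3/2}\,d\theta<0 .
\]
\end{lemma}

\textit{Proof.} Substitute $\tan(\theta/2)=(a_1w+a_2)/(a_3w+a_4)$, with real coefficients and $a_1a_4-a_2a_3=1$. Then $d\theta=2\,dw/q$ and $p=R/q^2$, where $R$ is a polynomial of degree at most four and
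\[
q(w)=(a_1w+a_2)^2+(a_3w+a_4)^2=Aw^2+2Bw+C,\qquad B^2<AC .
\]
As $\beta$ runs over $(1,\infty)$, the cross ratio of $-\beta,-1/\beta,1/\beta,\beta$ takes every value that is possible for four points in cyclic order. So we can choose the substitution in such a way that the zeros of $p$ correspond to these points and $I$ corresponds to $(1/\beta,\beta)$. Multiplying $p$ by a positive constant, we have
\[
R(w)=-(w^4-\lambda w^2+1),\quad\lambda=\beta^2+\beta^{-2}>2,\qquad p^{-3/2}d\theta=2q^2R^{-3/2}dw .
\]
The function $q^2R^{-3/2}$ is holomorphic in the closed right half-plane outside $[1/\beta,\beta]$, and it is $O(|w|^{-2})$ at infinity. We can therefore deform the loop into the imaginary axis, oriented upwards. There $R(it)^{1/2}=iE(t)^{1/2}$, with $E(t)=t^4+\lambda t^2+1$. Put $I_k=\int_\R t^kE^{-3/2}dt$. These integrals vanish for odd $k$, and the change $t\mapsto1/t$ shows that $I_4=I_0$. Hence
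\begin{align*}
-\frac12\oint_\gamma p^{-3/2}d\theta&=\int_\R q(it)^2E^{-3/2}dt\\
&=(A^2+C^2)I_0-(2AC+4B^2)I_2>2AC\,(I_0-3I_2).
\end{align*}
Finally, the change $t=\tan\omega$ gives
\[
2(I_0-3I_2)=\int_\R\frac{t^4-6t^2+1}{E^{3/2}}\,dt=\int_{-\pi/2}^{\pi/2}\cos4\omega\,\Big(1+\frac{\lambda-2}{8}(1-\cos4\omega)\Big)^{-3/2}d\omega .
\]
This is positive, because $\cos4\omega$ has mean zero and the second factor is a strictly increasing function of $\cos4\omega$. \proofend

In the rest of this section $e_\theta=(\sin\theta,\cos\theta)$, and $h(\theta)=\sup_{z\in K}\la z,e_\theta\ra$ is the support function of $K$, finite on a set $\Theta$. For the parabola $K=\{y\le a-x^2/(4a)\}$, with $a>0$, we have $\Theta=(-\pi/2,\pi/2)$, and we use
\[
h=\frac{a}{\cos\theta},\qquad Q_\theta(t)=t\cos\theta-a,\qquad\ell_\theta(t)=\frac{\sqrt a}{\pi\cos\theta}.
\]
For the ellipse $K=\{x^2/a^2+y^2/b^2\le1\}$, the set $\Theta$ is the whole circle, and we use
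\[
h^2=a^2\sin^2\theta+b^2\cos^2\theta,\qquad Q_\theta(t)=t^2-h^2,\qquad\ell_\theta(t)=\frac{ab\,t}{\pi h^2}.
\]
In both cases
\begin{equation}\label{dg}
\pp_t\big(\ell_\theta\,Q_\theta^{-1/2}\big)=-c\,Q_\theta^{-3/2},
\end{equation}
where $c=\sqrt a/(2\pi)$ for the parabola and $c=ab/\pi$ for the ellipse. Define $g_\theta(t)=\ell_\theta(t)Q_\theta(t)^{-1/2}$ for $t>h(\theta)$ and $g_\theta(t)=0$ otherwise, and put
\[
G(z,\sigma)=\int_\Theta g_\theta\big(\la z,e_\theta\ra-\sigma\big)\,d\theta,\qquad z\in\R^2,\ \sigma\ge0 .
\]
Since $K$ is convex, the distance from $z$ to $K$ is $d(z)=\max_\theta(\la z,e_\theta\ra-h(\theta))^+$. So $G(z,\sigma)=0$ for $\sigma\ge d(z)$.

\begin{proposition}\label{G}
Let $z\in\Omega$. Then $G(z,0)=1$, and on $[0,d(z))$ the function $G(z,\cdot)$ is smooth and positive, with $\pp_\sigma G<0$.
\end{proposition}

\textit{Proof.} For the parabola, the change $m=\tan\theta$ gives
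\[
G(z,0)=\frac{\sqrt a}{\pi}\int\frac{dm}{\sqrt{y+mx-a(1+m^2)}}=1,
\]
where the integral is taken between the two real roots of the radicand. For the ellipse, write $z=L\zeta$ with $L=\operatorname{diag}(a,b)$ and $r=|\zeta|>1$. Let $\omega$ be the angle between $\zeta$ and the unit vector $Le_\theta/h$. Then $|d\omega|=ab\,h^{-2}|d\theta|$ and $\la z,e_\theta\ra=hr\cos\omega$. With $s=r\sin\omega$ we get
\[
G(z,0)=\frac1\pi\int_{r\cos\omega>1}\frac{r\cos\omega\,d\omega}{\sqrt{r^2\cos^2\omega-1}}=\frac1\pi\int_{s^2<r^2-1}\frac{ds}{\sqrt{r^2-1-s^2}}=1 .
\]

Now let $0\le\sigma<d(z)$, and choose $\theta_0\in\Theta$ with $\la z,e_{\theta_0}\ra-\sigma>h(\theta_0)$. The function
\[
p(\theta)=Q_\theta\big(\la z,e_\theta\ra-\sigma\big)
\]
is a trigonometric polynomial of degree at most two. It is positive at $\theta_0$, and also at $\theta_0+\pi$ because $\sigma\ge0$. It takes a negative value on each of the two arcs between these points: at $\theta=\pm\pi/2$ for the parabola, and where $\la z,e_\theta\ra=\sigma$ for the ellipse. So $p$ has exactly four zeros, all simple. The set of $\theta\in\Theta$ where $\la z,e_\theta\ra-\sigma>h(\theta)$ is the arc $I$ of $\{p>0\}$ that contains $\theta_0$.

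The factor $\ell_\theta(\la z,e_\theta\ra-\sigma)$ is holomorphic in $\theta$ near $\ov I$. With $\gamma$ as in Lemma \ref{elliptic}, we thus have
\[
0<G(z,\sigma)=\frac12\oint_\gamma\ell_\theta\big(\la z,e_\theta\ra-\sigma\big)\,p^{-1/2}\,d\theta .
\]
The loop can be kept fixed when $\sigma$ varies slightly. Hence $G$ is smooth in $\sigma$, and \eqref{dg} and Lemma \ref{elliptic} give $\pp_\sigma G=\frac c2\oint_\gamma p^{-3/2}d\theta<0$. \proofend

\textit{Proof of Theorem \ref{T3}.} Define
\[
u(z)=\int_0^{d(z)}G(z,\sigma)\sin\sigma\,d\sigma,\qquad z\in\R^2 .
\]
This function vanishes on $K$. Since $g_\theta\ge0$ and $G\le1$, Fubini's theorem gives
\[
u(z)=\int_\Theta w_\theta\big(\la z,e_\theta\ra\big)\,d\theta,\qquad w_\theta(t)=\int_0^\infty g_\theta(t-\sigma)\sin\sigma\,d\sigma .
\]
The function $w_\theta(t)$ is continuous in $(\theta,t)$, and $w_\theta''+w_\theta=g_\theta$ in the sense of distributions. When $z$ stays in a bounded set, only a compact subset of $\Theta$ contributes to the integral. So $u$ is continuous and, again by Fubini's theorem,
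\[
\Delta u+u=G(\cdot,0)=\chi_\Omega
\]
in the sense of distributions in $\R^2$. Therefore $u\in C^1(\R^2)$, and $u=|\nabla u|=0$ on $\pp\Omega$. Boundary regularity for the Dirichlet problem gives $u\in C^\infty(\ov\Omega)$.

Let $z\in\Omega$, $d=d(z)$ and $G_*=\lim_{\sigma\uparrow d}G(z,\sigma)\ge0$. Integrating by parts and using Proposition \ref{G}, we find
\[
u(z)=(1-\cos d)\,G_*+\int_0^d(1-\cos\sigma)\,|\pp_\sigma G|\,d\sigma,\qquad G_*+\int_0^d|\pp_\sigma G|\,d\sigma=1 .
\]
Thus $u(z)$ is the mean of $1-\cos\sigma$ for a probability measure with positive density on $(0,d)$. It follows that $0<u(z)<2$. \proofend

\section{Epigraphs asymptotic to a wedge}\label{s:wed}

The domains of Theorem \ref{T4} are perturbations of a superlevel set of the entire solution $e^{y\cos\ep}\cosh(x\sin\ep)$ of $\Delta u=u$.

\medskip

\textit{Proof of Theorem \ref{T4}.} If $u=\sinh v$, the problem becomes
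\[
\Delta v=(1-|\nabla v|^2)\tanh v\ \mbox{ and }\ v>0\ \mbox{ in }\Omega,\qquad v=0\ \mbox{ and }\ |\nabla v|=1\ \mbox{ on }\pp\Omega .
\]
We look for the level curves $\{v=s\}$ as graphs $y=Y(x,s)$, with $(x,s)$ in $H=\R\times[0,\infty)$ and $Y_s>0$. Then $v_y=1/Y_s$ and $v_x=-Y_x/Y_s$. The boundary condition says that $\mathcal B(Y):=Y_s^2-1-Y_x^2$ vanishes for $s=0$, and the equation reads
\[
\mathcal E(Y):=Y_s^2Y_{xx}-2Y_xY_sY_{xs}+(1+Y_x^2)Y_{ss}+Y_s\,\mathcal B(Y)\tanh s=0 .
\]
For $Y^\ep=\big(s-\log\cosh(x\sin\ep)\big)/\cos\ep$, a direct computation gives
\[
\mathcal B(Y^\ep)=\frac{\tan^2\ep}{\cosh^2(x\sin\ep)},\qquad\cosh s\ \mathcal E(Y^\ep)=-\frac{e^{-s}}{\cos\ep}\,\mathcal B(Y^\ep).
\]

We put $Y=Y^\ep+w/\cosh s$ and consider the map
\[
\mathcal F(\ep,w)=\big(\cosh s\ \mathcal E(Y),\ \mathcal B(Y)|_{s=0}\big)
\]
from $(-1,1)\times C^{2,1/2}(H)$ to $C^{0,1/2}(H)\times C^{1,1/2}(\R)$, where the H\"older spaces carry their global norms. It is well defined, because each term of $\mathcal E(Y)$ that involves $w$ contains a factor $1/\cosh s$. It is a polynomial of degree three in $w$ and its derivatives. The coefficients depend continuously on $\ep$ in these norms, since the same is true of $Y^\ep_s=1/\cos\ep$, of $Y^\ep_x=-\tan\ep\,\tanh(x\sin\ep)$, and of their derivatives. Moreover $\mathcal F(0,0)=0$ and
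\[
D_w\mathcal F(0,0)\,w=\big(\Delta w-w,\ 2w_s|_{s=0}\big).
\]
This is the Neumann problem for $\Delta-1$ in a half-plane, which is an isomorphism between these spaces. The implicit function theorem gives $w_\ep$ with $\mathcal F(\ep,w_\ep)=0$ and $w_\ep\to0$ as $\ep\to0$.

For small $\ep>0$ we have $Y_s\ge1/2$. So $(x,s)\mapsto(x,Y(x,s))$ is a $C^2$ diffeomorphism from $H$ onto $\{y\ge\varphi(x)\}$, where $\varphi=Y(\cdot,0)$. The function $\varphi$ is uniformly Lipschitz and $\varphi(x)+|x|\tan\ep$ is bounded. The formula $u(x,Y(x,s))=\sinh s$ defines the required unbounded solution. \proofend

\end{document}
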